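\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MV}{MV}
\title{The exceptions to Euler's formula in Waring's problem\\[3pt]
\large A separated-weight proof with a quadratic bound in Ridout's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
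\begin{document}
\maketitle

\begin{abstract}
Let $g(k)$ be the least number of $k$th powers needed to represent every
positive integer. We prove that the exponents $k$ with
$g(k)\ne2^k+\lfloor(3/2)^k\rfloor-2$ lie in three intervals of the form
$[K,10K)$ and make up at most thirty blocks of consecutive integers. Those
above $10^{13}$ lie in two intervals of the form $[K,300K)$. We do not
prove that there are no exceptions. The same argument bounds the number of
large solutions in Ridout's theorem, with exponent $1+\delta$ and $r$
algebraic targets, by $1200\,\delta^{-2}\log(3r)$. The earlier bounds were
at least cubic in $1/\delta$. The proof combines an auxiliary polynomial
of bounded total weighted degree with a zero estimate in which the ratio
of successive weights need not grow with the number of variables.
\end{abstract}
\tableofcontents

\section{The theorems and the plan of the proof}\label{sec:main}

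Let $g(k)$ be the least $s$ such that every positive integer is a sum of
at most $s$ positive $k$th powers. The conjecture that goes back to
J.~A.~Euler is
\begin{equation}\label{eq:euler}
 g(k)=2^k+\lfloor(3/2)^k\rfloor-2 .
\end{equation}
Write $\cE$ for the set of $k$ for which \eqref{eq:euler} is false.
Mahler \cite{mahler} deduced from Ridout's theorem \cite{ridout} that
$\cE$ is finite. Kubina and Wunderlich \cite{kw} verified that every
element of $\cE$ exceeds $471\,600\,000$. The formula holds whenever
$\|(3/2)^k\|\ge(3/4)^k$, where $\|\cdot\|$ is the distance to the nearest
integer, but effective lower bounds such as Zudilin's $0.5803^k$
\cite{zudilin} are far weaker. By a \emph{block} we mean a set of
consecutive integers.

\begin{theorem}\label{thm:waring}
The exceptional set $\cE$ has the following properties.
\begin{enumerate}
\item[\rm(i)] It is contained in three intervals of the form $[K,10K)$.
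\item[\rm(ii)] It is a union of at most $30$ blocks.
\item[\rm(iii)] Its elements $k\ge10^{13}$ are contained in two intervals
of the form $[K,300K)$.
\end{enumerate}
\end{theorem}

This falls short of Euler's conjecture. The proof does not locate the
intervals, and it does not bound the lengths of the blocks.

The second theorem concerns the general approximation problem behind
Mahler's argument. Let $h$ be the absolute logarithmic Weil height, and
extend each of the usual absolute values $|\cdot|_v$ of $\Q$ to $\Qb$ in a
fixed way. A \emph{Ridout system} consists of the following data:
\begin{itemize}
\item a Galois-stable set $\cA$ of $r$ algebraic numbers of height at most
$h_0$;
\item disjoint finite sets $S,T$ of places of $\Q$ with
$\infty\in S\cup T$, and targets $\alpha_v\in\cA$ for $v\in S$;
\item real numbers $e_v\ge0$ for $v\in S$ and $d_v\ge0$ for $v\in T$, with
\[
 \sum_{v\in T}d_v=1,\qquad \sum_{v\in S}e_v=\rho=1+\delta>1.
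\]
\end{itemize}
A \emph{solution of level $t>0$} is a rational number $\xi\notin\cA$ such
that
\begin{equation}\label{eq:system}
 |\xi-\alpha_v|_v\le e^{-e_vt}\ \ (v\in S),\qquad
 |\xi|_v\le e^{d_vt}\ \ (v\in T),\qquad
 |\xi|_v\le1\ \ (v\notin S\cup T).
\end{equation}

\begin{theorem}\label{thm:ridout}
For every Ridout system with $0<\delta\le1$, at most
\[
 1200\,\delta^{-2}\log(3r)
\]
rational numbers are solutions of some level $t\ge\max(h_0+1,2/\delta)$.
\end{theorem}

For example, let $\alpha$ be a real algebraic number of degree $r\ge2$,
and let $b\ge2$ be an integer. A fraction $p/b^n$ with
$|\alpha-p/b^n|\le b^{-(1+\delta)n}$ is a solution of level $n\log b$ of a
system with $S=\{\infty\}$. Another case is a uniform version of Mahler's
theorem.

\begin{corollary}\label{cor:mahler}
Let $a>b\ge2$ be coprime integers and $0<\delta\le1$. The positive
integers $k$ with $\|(a/b)^k\|\le a^{-\delta k}$ form a union of at most
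$2200\,\delta^{-2}$ blocks.
\end{corollary}

Bombieri and van der Poorten \cite{bvdp} gave a bound polynomial in
$1/\delta$ for the number of large solutions in Roth's theorem. For
Ridout's theorem, the best earlier bound known to us is that of Bugeaud
and Evertse \cite{be}, of order
$\delta^{-3}\log(2r)\log(\delta^{-1}\log2r)$ with a large numerical
constant. It also covers unrestricted denominators, which
Theorem~\ref{thm:ridout} does not.

\subsection{Why a single total degree suffices}

Suppose that $\xi_1,\ldots,\xi_m$ are solutions of rapidly increasing
levels $t_1,\ldots,t_m$, and give the variable $X_i$ the weight $t_i$. The
bounds on the size of the $\xi_i$ involve the same places in the same
proportions. The cost of evaluating a polynomial at
$(\xi_1,\ldots,\xi_m)$ is therefore governed by its total weighted degree
$H$. Such a polynomial can be made to vanish to weighted order $uH$ at all
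the points $(\alpha,\ldots,\alpha)$, $\alpha\in\cA$, as soon as $ru^m<1$.
The product formula asks for $\rho u>1$. Both conditions can be met when
\begin{equation}\label{eq:threshold}
 \rho^m>r .
\end{equation}
Thus about $\delta^{-1}\log r$ variables are enough, where the usual proof
takes about $\delta^{-2}\log r$. In Waring's problem $r=2$ and
$\rho=\log4/\log3=1.261859\ldots$, slightly more than
$2^{1/3}=1.259921\ldots$.

It remains to find a derivative of small weight that does not vanish at
$(\xi_1,\ldots,\xi_m)$. Every factor lost in the separation of the levels
increases the final count. We therefore prove a zero estimate in which the
ratio $10$ serves for any number of variables.

\subsection{Organization and earlier methods}

Section~\ref{sec:reduction} attaches a solution of \eqref{eq:system} to
each exceptional exponent. Section~\ref{sec:zero} proves the zero
estimate, and Section~\ref{sec:aux} applies it to an auxiliary polynomial.
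The parameters are chosen in Section~\ref{sec:parameters}.

The overall scheme is that of Thue, Siegel and Roth. The zero estimate
follows the approach to Roth's lemma through Faltings's product theorem
\cite{faltings,evertse}. It cuts by derivatives of different orders, as in
Demailly's self-intersection inequality \cite{demailly}. The use of two
nested weighted simplices, and the comparison of the weights of two sets
of normal coordinates, are techniques of separated-weight interpolation;
see \cite{oai} and \cite[Section~3]{chud}.

\section{Exceptional exponents and their rational approximations}
\label{sec:reduction}

\subsection{The system attached to Waring's problem}

Put
\[
 q_k=\lfloor(3/2)^k\rfloor,\qquad R_k=2^k(q_k+1)-3^k>0,\qquad
 x_k=(q_k+1)(2/3)^k=1+R_k/3^k .
\]
By the work of Dickson, Pillai, Rubugunday and Niven, for $k\ge6$ formula
\eqref{eq:euler} holds if and only if $R_k\ge q_k$; see \cite{vw}. Hence
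\begin{equation}\label{eq:xk}
 0<x_k-1<2^{-k}\qquad(k\in\cE).
\end{equation}
The \emph{Waring system} is the Ridout system with $\cA=\{0,1\}$, $h_0=0$,
$S=\{\infty,2\}$, $T=\{3\}$ and
\[
 \alpha_\infty=1,\qquad\alpha_2=0,\qquad
 e_\infty=e_2=\frac{\log2}{\log3},\qquad d_3=1 .
\]

\begin{lemma}[The solution attached to an exception]\label{lem:waring}
Let $k\in\cE$.
\begin{enumerate}
\item[\rm(a)] The number $x_k$ is a solution of level $k\log3$ of the
Waring system, and $h(x_k)\ge k\log2$.
\item[\rm(b)] The set of $k'\in\cE$ with $x_{k'}=x_k$ is a block.
\item[\rm(c)] If $k'\in\cE$, $k'>k$ and $x_{k'}\ne x_k$, then
$k'>1.26\,k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The conditions at the primes follow from the definition of $x_k$. By
\eqref{eq:xk}, the condition at infinity holds, $x_k\notin\{0,1\}$, and
the denominator of $x_k$ exceeds $2^k$.

(b) Suppose that $k<j<k'$, where $k,k'\in\cE$ and $x_k=x_{k'}=x$. The
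number
\[
 N=x(3/2)^j=(q_k+1)(3/2)^{j-k}=(q_{k'}+1)(2/3)^{k'-j}
\]
has a denominator dividing both a power of $2$ and a power of $3$, so it
is an integer. By \eqref{eq:xk} for $k'$,
\[
 0<2^jN-3^j=3^j(x-1)<\tfrac12(3/2)^j\le q_j<2^j .
\]
It follows that $N=q_j+1$ and $R_j<q_j$. Thus $j\in\cE$ and $x_j=x$.

(c) The difference $x_k-x_{k'}$ is a nonzero integer multiple of
$2^k/3^{k'}$. Its absolute value is less than $2^{-k}$ by \eqref{eq:xk}.
Hence $3^{k'}>4^k$.
\end{proof}

\subsection{Gaps and heights in a general system}

Since $\cA$ is Galois-stable,
\begin{equation}\label{eq:targets}
 \sum_v\sum_{\alpha\in\cA}\log\max(1,|\alpha|_v)
 =\sum_{\alpha\in\cA}h(\alpha)\le rh_0 .
\end{equation}

\begin{lemma}[Two consequences of the product formula]\label{lem:gap}
Let $\xi$ be a solution of level $t$ of a Ridout system.
\begin{enumerate}
\item[\rm(a)] If $t\ge2/\delta$ and $\xi'\ne\xi$ is a solution of level
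$t'\ge t$, then $t'\ge(1+\delta/2)t$.
\item[\rm(b)] If $t\ge2r(h_0+1)$, then $h(\xi)\ge t/(2r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a factor $2$ at infinity, $|\xi-\xi'|_v$ is at most $e^{-e_vt}$ on
$S$, at most $e^{d_vt'}$ on $T$, and at most $1$ elsewhere. The product
formula gives $t'\ge\rho t-\log2$, which proves (a).

For (b), apply the product formula to the nonzero rational number
$\prod_{\alpha\in\cA}(\xi-\alpha)$. At $v\in S$ use \eqref{eq:system} for
the factor $\xi-\alpha_v$. Bound every other factor by
$\max(1,|\xi|_v)\max(1,|\alpha|_v)$, multiplied by $2$ at infinity. With
\eqref{eq:targets} this gives $\rho t\le r(h(\xi)+h_0+\log2)$.
\end{proof}

\section{A separated-weight zero estimate}\label{sec:zero}

\subsection{Weighted orders and the exact statement}

For a multi-index $s$, write $\partial^s$ for the corresponding partial
derivative divided by $s_1!\cdots s_m!$. Given positive real weights
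$w=(w_1,\ldots,w_m)$, the weighted order of a polynomial $P$ at a point
$p$ is
\[
 \ord_pP=\min\{w\cdot s:\ \partial^sP(p)\ne0\}.
\]
Let $\|P\|_1$ be the sum of the absolute values of the coefficients. If
$P$ has ordinary total degree at most $D$, the binomial theorem gives
\begin{equation}\label{eq:derivnorm}
 \sum_s\|\partial^sP\|_1\le2^D\|P\|_1 .
\end{equation}

Fix one of the two \emph{shapes}
\begin{equation}\label{eq:shapes}
 \begin{aligned}
 &\text{simplex:}& Q_n&=\{y\in\R_{\ge0}^n:y_1+\cdots+y_n\le1\},
   &\beta_n&=1;\\
 &\text{cube of side $c$:}& Q_n&=[0,c]^n, &\beta_n&=n!\,c^n .
 \end{aligned}
\end{equation}
In both cases $\beta_n=n!\vol Q_n$ and $\beta_0=1$. Fix also $\omega>1$
and real numbers $0=b_0<b_1<\cdots<b_m$, and put
\begin{equation}\label{eq:B}
 B_n=\prod_{j=0}^{n-1}(b_n-b_j),\qquad
 \Gamma=\max_{1\le n\le m}\frac{n\beta_{n-1}}{B_n}.
\end{equation}
We require
\begin{equation}\label{eq:admissible}
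 B_n>\beta_n\,\omega^{-n}\qquad(1\le n<m).
\end{equation}

\begin{theorem}[Zero estimate]\label{thm:zero}
Assume \eqref{eq:admissible} and $w_{i+1}\ge\omega w_i$ for $1\le i<m$.
Let $H>0$. Let $P\in\Z[X_1,\ldots,X_m]$ be nonzero, of total degree at
most $D$, and suppose that $(w_1l_1,\ldots,w_ml_m)\in HQ_m$ for every
monomial $X^l$ of $P$. Put $\lambda=\log\|P\|_1+D\log2$. If $\xi\in\Qb^m$
satisfies
\begin{equation}\label{eq:largeheight}
 \frac{h(\xi_i)}{w_i}>\frac{\Gamma\lambda}{H}\qquad(1\le i\le m),
\end{equation}
then $\ord_\xi P\le b_mH$.
\end{theorem}

\subsection{Three bounds at an isolated zero}

We use two published inequalities. Let $f_1,\ldots,f_n$ be nonzero
polynomials in $n$ variables over a number field $L$, with Newton
polytopes $\Delta_1,\ldots,\Delta_n$. Let $p$ run over their isolated
common zeros in $(\Qb^\times)^n$, with multiplicities $\mu_p$. Normalize
the mixed volume by $\MV(\Delta,\ldots,\Delta)=n!\vol\Delta$. Bernstein's
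theorem \cite{bernstein} states that
\begin{equation}\label{eq:bk}
 \sum_p\mu_p\le\MV(\Delta_1,\ldots,\Delta_n).
\end{equation}
Its arithmetic analogue is due to Mart\'inez and Sombra \cite{ms}. For the
canonical height attached to the unit segment $I_i$ on the $i$th
coordinate axis, it reads
\begin{equation}\label{eq:ms}
 \sum_p\mu_p\,h(p_i)\le\sum_{j=1}^n
 \MV(I_i,\Delta_1,\ldots,\Delta_{j-1},\Delta_{j+1},\ldots,\Delta_n)\,
 \ell(f_j).
\end{equation}
Here $\ell(f)=\sum_v\frac{[L_v:\Q_v]}{[L:\Q]}\log|f|_v$, the sum being
over the places of $L$. The norm $|f|_v$ is the sum of the absolute values
of the coefficients at an archimedean place, and their maximum at a finite
place.

\begin{lemma}\label{lem:isolated}
Let $f_1,\ldots,f_n$ be polynomials in $Y_1,\ldots,Y_n$ with algebraic
integer coefficients and with exponents in a convex body $\Delta$. Suppose
that every conjugate of every $f_j$ has $\|\cdot\|_1\le e^\lambda$. Let
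$p\in(\Qb^\times)^n$ be an isolated common zero, of multiplicity $\mu$.
Then, for any positive weights $w_1,\ldots,w_n$ and any $i$,
\[
 \frac{\prod_j\ord_pf_j}{w_1\cdots w_n}\le\mu\le n!\vol\Delta,
 \qquad
 \mu\,h(p_i)\le n!\,\lambda\vol(\pi_i\Delta),
\]
where $\pi_i$ forgets the $i$th coordinate and a point has
zero-dimensional volume $1$.
\end{lemma}

\begin{proof}
The two upper bounds follow from \eqref{eq:bk} and \eqref{eq:ms}. Indeed,
mixed volumes are monotone, $\ell(f_j)\le\lambda$, and
$\MV(I_i,\Delta,\ldots,\Delta)=(n-1)!\vol(\pi_i\Delta)$.

For the lower bound, continuity and scaling reduce us to integer weights.
The substitution $Y_i=p_i+z_i^{w_i}$ is finite and flat of degree
$w_1\cdots w_n$, so it multiplies the local colength by that number. It
turns weighted orders into ordinary orders at the origin. An isolated
intersection of $n$ hypersurfaces has multiplicity at least the product of
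their ordinary orders \cite[Section~12.4]{fulton}.
\end{proof}

\subsection{From the chain of derivatives to a constant coordinate}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Suppose that $\ord_\xi P>b_mH$. By \eqref{eq:largeheight} no $\xi_i$ is
zero, and we work in the torus $\mathbb G_{\mathrm m}^m$ over $\Qb$.

\emph{Step 1: choice of a component.} Let $W_j$ be the closed set on which
$P$ has order greater than $b_jH$. Then
$W_0\supset W_1\supset\cdots\supset W_m\ni\xi$. Let $c_j$ be the least
codimension of a component of $W_j$ through $\xi$, so that
$1\le c_0\le\cdots\le c_m\le m$. Let $n$ be the least index with
$c_n\le n$. Then $n\ge1$ and
\begin{equation}\label{eq:codim}
 c_j\ge j+1\quad(0\le j<n),\qquad c_n=n .
\end{equation}
Choose a component $Z$ of $W_n$ through $\xi$ of codimension $n$.

\emph{Step 2: a complete intersection along $Z$.} We choose successively
\[
 f_j=\sum_{w\cdot s\le b_jH}\zeta_{j,s}\,\partial^sP\qquad(0\le j<n),
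\]
with roots of unity $\zeta_{j,s}$, so that every component of
$\{f_0=\cdots=f_j=0\}$ through $\xi$ has codimension $j+1$. Before $f_j$
is chosen, the components through $\xi$ have codimension $j$. By
\eqref{eq:codim}, none of them is contained in $W_j$. The vanishing of
$f_j$ on any one of them is thus a proper linear condition on the
$\zeta_{j,s}$. Tuples of roots of unity are Zariski dense, so these
finitely many conditions can be avoided.

It follows that $Z$ is a component of the scheme $\mathcal X$ defined by
$f_0,\ldots,f_{n-1}$. Let $\mu$ be the length of the local ring of
$\mathcal X$ at the generic point of $Z$. Since $Z\subset W_n$,
\begin{equation}\label{eq:orders}
 \ord_pf_j>(b_n-b_j)H\qquad(p\in Z,\ 0\le j<n).
\end{equation}

\emph{Step 3: slices.} Call a set $A\subset\{1,\ldots,m\}$ of size $n$
\emph{normal} if the coordinates outside $A$ form a transcendence basis of
$\Qb(Z)$, and put $w_A=\prod_{i\in A}w_i$. There is a dense open set
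$Z^\circ\subset Z$ whose points are smooth on $Z$, lie on no other
component of $\mathcal X$, and have the coordinates outside $A$ as local
coordinates on $Z$ for every normal $A$.

Take $p\in Z^\circ$ and a normal set $A$, and fix the coordinates outside
$A$ at their values at $p$. This gives $n$ polynomials in $n$ variables
with an isolated common zero at $(p_i)_{i\in A}$. Its multiplicity is
$\mu$. Indeed, $\mathcal O_{\mathcal X,p}$ is a complete intersection,
hence Cohen--Macaulay. The elements $X_i-p_i$, $i\notin A$, form a system
of parameters in it, and they generate the maximal ideal of
$\mathcal O_{Z,p}$. Their colength therefore equals their multiplicity,
which is $\mu$ by the associativity formula
\cite[Theorems~14.7 and~17.11]{matsumura}.

Fixing variables cannot lower the orders in \eqref{eq:orders}. The
exponents of the resulting polynomials lie in
$\Delta_A=\{l\in\R^A:(w_il_i)_{i\in A}\in HQ_n\}$. By
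Lemma~\ref{lem:isolated},
\begin{equation}\label{eq:twosided}
 \frac{B_nH^n}{w_A}\le\mu\le\frac{\beta_nH^n}{w_A}
 \qquad\text{for every normal }A .
\end{equation}

\emph{Step 4: some coordinate is constant on $Z$.} Suppose that none is;
in particular $n<m$. Let $A$ be the set of $i$ such that, on $Z$, the
function $X_i$ is algebraic over $\Qb(X_1,\ldots,X_{i-1})$. Let $A'$ be
the set of $i$ such that it is algebraic over $\Qb(X_{i+1},\ldots,X_m)$.
Both sets are normal.

For a set $I$ of indices, let $\nu(I)$ be $|I|$ minus the transcendence
degree of $(X_i)_{i\in I}$ on $Z$. Transcendence degree is submodular, so
for each index $a$
\[
 |A\cap[1,a]|+|A'\cap[a,m]|=\nu([1,a])+\nu([a,m])
 \le\nu([1,m])+\nu(\{a\})=n .
\]
Thus $|A\cap[1,a]|\le|A'\cap[1,a-1]|$. For each $j$, the $j$th element of
$A'$ is consequently smaller than the $j$th element of $A$, and so
$w_A\ge\omega^nw_{A'}$. The lower bound in \eqref{eq:twosided} for $A'$
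and the upper bound for $A$ now give $B_n\le\beta_n\omega^{-n}$, contrary
to \eqref{eq:admissible}.

\emph{Step 5: the height of the constant.} Let $X_i$ be constant on $Z$.
Its value is $\xi_i$. Take any normal set $A$, which necessarily contains
$i$. Choose $p\in Z^\circ$ whose coordinates outside $A$ are roots of
unity. The polynomials of Step~3 then have algebraic integer coefficients.
By \eqref{eq:derivnorm}, all their conjugates have
$\|\cdot\|_1\le e^\lambda$. The last bound of Lemma~\ref{lem:isolated}
gives
\[
 \mu\,h(\xi_i)\le n\lambda\,\frac{\beta_{n-1}H^{n-1}w_i}{w_A}.
\]
Together with the lower bound in \eqref{eq:twosided}, this yields
$h(\xi_i)/w_i\le n\beta_{n-1}\lambda/(B_nH)$, which contradicts
\eqref{eq:largeheight}.
\end{proof}

\section{The auxiliary polynomial and its nonzero derivative}
\label{sec:aux}

\subsection{Vanishing at the targets}

Fix a Ridout system, an integer $m\ge1$, and real numbers $0<c\le1$ and
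$0<u<1$. Put
\[
 \Sigma(z)=\{y\in[0,c]^m:y_1+\cdots+y_m\le z\},\qquad V(z)=\vol\Sigma(z).
\]
Assume that $rV(u)<V(1)$, and define
\begin{equation}\label{eq:kappa}
 \kappa=\frac{rV(u)}{V(1)-rV(u)},\qquad
 E=\kappa(h_0+\log2)+rh_0+\log4 .
\end{equation}
The body $\Sigma(1)$ is contained in both shapes \eqref{eq:shapes}.

We use Siegel's lemma in the form that follows from the theorem of
Bombieri and Vaaler \cite{bv}; see also \cite[Section~2.9]{bg}. A
Galois-stable system of $M<N$ linear forms in $N$ variables, each of
projective height at most $\eta$, has a common zero
$x\in\Z^N\setminus\{0\}$ with
\begin{equation}\label{eq:siegel}
 \log\max_i|x_i|\le\frac M{N-M}\Bigl(\eta+\tfrac12\log N\Bigr).
\end{equation}

\begin{lemma}[The auxiliary polynomial]\label{lem:aux}
Fix weights $0<w_1\le\cdots\le w_m$. For all large $H$ there is a nonzero
$P\in\Z[X_1,\ldots,X_m]$ whose monomials $X^l$ satisfy
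$(w_il_i)_i\in H\Sigma(1)$, such that
\[
 \ord_{(\alpha,\ldots,\alpha)}P>uH\quad(\alpha\in\cA),\qquad
 \log\|P\|_1\le\kappa(h_0+\log2)\frac H{w_1}+o(H).
\]
\end{lemma}

\begin{proof}
There are $N\sim V(1)H^m/(w_1\cdots w_m)$ unknown coefficients. A
derivative $\partial^sP$ is identically zero if $w_is_i>cH$ for some $i$.
It is therefore enough to impose $\partial^sP(\alpha,\ldots,\alpha)=0$ for
$\alpha\in\cA$ and $(w_is_i)_i\in H\Sigma(u)$. This is a Galois-stable
system of $M\sim rV(u)H^m/(w_1\cdots w_m)$ equations. Their nonzero
coefficients have the form $\prod_i\binom{l_i}{s_i}\alpha^{l_i-s_i}$ with
$\sum_il_i\le H/w_1$. Each equation thus has height at most
$(h_0+\log2)H/w_1$. Apply \eqref{eq:siegel}, noting that
$M/(N-M)\to\kappa$ and $\log N=o(H)$.
\end{proof}

\subsection{The product formula for one derivative}

\begin{proposition}[Exclusion of a separated chain]\label{prop:chain}
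Keep the preceding data. Choose either shape in \eqref{eq:shapes}, and
numbers $\omega,b_1,\ldots,b_m$ satisfying \eqref{eq:admissible}, with
$b_m<u$ and
\begin{equation}\label{eq:G}
 G:=\rho(u-b_m)-(1-b_m)>0 .
\end{equation}
Then there are no solutions $\xi_1,\ldots,\xi_m$ of levels
$t_1,\ldots,t_m$ such that
\begin{equation}\label{eq:chain}
 t_{i+1}\ge\omega t_i\ \ (1\le i<m),\qquad t_1>\frac EG,\qquad
 \frac{h(\xi_i)}{t_i}>\frac{\Gamma E}{t_1}\ \ (1\le i\le m).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that such solutions exist. Put $w_i=t_i$,
$\xi=(\xi_1,\ldots,\xi_m)$ and $D=H/t_1$, and take $P$ from
Lemma~\ref{lem:aux}. Its total degree is at most $D$. For large $H$ we
have $\log\|P\|_1+D\log2\le ED$, so the last condition in \eqref{eq:chain}
implies \eqref{eq:largeheight}. Theorem~\ref{thm:zero} supplies a
derivative $F=\partial^sP$ with
\[
 F(\xi)\ne0,\qquad w\cdot s=\sigma H,\qquad0\le\sigma\le b_m .
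\]
The polynomial $F$ has integer coefficients and $\|F\|_1\le2^D\|P\|_1$.
Its monomials satisfy $w\cdot l\le(1-\sigma)H$, and its order at each
$(\alpha,\ldots,\alpha)$ exceeds $(u-\sigma)H$.

Put $C_\infty=4^D\|P\|_1$, and $C_v=1$ at the finite places. For $v\in S$,
expand $F$ about $(\alpha_v,\ldots,\alpha_v)$. By \eqref{eq:system} and
\eqref{eq:derivnorm},
\[
 |F(\xi)|_v\le C_v\max(1,|\alpha_v|_v)^D\,e^{-e_v(u-\sigma)H}.
\]
For $v\in T$, expansion in monomials gives
$|F(\xi)|_v\le C_v\,e^{d_v(1-\sigma)H}$. At all other places
$|F(\xi)|_v\le1$. The product formula for the nonzero rational number
$F(\xi)$, together with \eqref{eq:targets}, gives
\[
 \bigl(\rho(u-\sigma)-(1-\sigma)\bigr)H
 \le\log\|P\|_1+D\log4+rh_0D\le\frac{E}{t_1}H+o(H).
\]
Since $\rho>1$ and $\sigma\le b_m$, the left side is at least $GH$.
Letting $H\to\infty$ contradicts $t_1>E/G$.
\end{proof}

\section{Parameter selection and the number of exceptions}
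\label{sec:parameters}

Both applications use the same covering argument. Consider a set of real
numbers $t\ge1$ with finitely many elements in each bounded interval, and
suppose that it contains no $m$ elements with successive ratios at least
$\omega$. Then it is covered by $m-1$ intervals $[K,\omega K)$. To find
them, start each interval at the least element not yet covered.

\subsection{Three and four exceptional exponents}

\begin{proof}[Proof of Theorem~\ref{thm:waring}]
Use the Waring system, the simplex shape and $c=1$. Then
\[
 \rho=\frac{\log4}{\log3}>1.261859,\qquad
 \kappa=\frac{2u^m}{1-2u^m},\qquad E=(\kappa+2)\log2 .
\]
Let $k_1,\ldots,k_m\in\cE$ satisfy $k_{i+1}\ge\omega k_i$, and put
$\xi_i=x_{k_i}$ and $t_i=k_i\log3$. By Lemma~\ref{lem:waring}(a), we have
$h(\xi_i)/t_i\ge\log2/\log3$. Hence \eqref{eq:chain} holds as soon as
\begin{equation}\label{eq:k1}
 k_1>(\kappa+2)\max(\Gamma,1/G).
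\end{equation}
We make the two choices below. The entries in the lower part of the table
are computed from \eqref{eq:B}, \eqref{eq:kappa} and \eqref{eq:G}.
\begin{center}
\begin{tabular}{lll}
\toprule
 & $m=4$ & $m=3$\\
\midrule
$\omega$ & $10$ & $300$\\
$u$ & $0.84$ & $0.79365$\\
$b_1,\ldots,b_m$ & $0.101,\ 0.164,\ 0.21,\ 0.22$
 & $0.00334,\ 0.00541,\ 0.0056$\\
\midrule
$B_1$ & $0.101$ & $0.00334$\\
$B_2$ & $>0.0103$ & $>1.119\cdot10^{-5}$\\
$B_3$ & $>0.00105$ & $>2.4\cdot10^{-9}$\\
$B_4$ & $>1.4\cdot10^{-5}$ & \\
$\Gamma$ & $<3\cdot10^5$ & $<1.25\cdot10^9$\\
$2u^m$ & $0.99574272$ & $0.99980903\ldots$\\
$\kappa$ & $<234$ & $<5240$\\
$G$ & $>0.002$ & $>7\cdot10^{-6}$\\
right side of \eqref{eq:k1} & $<7.1\cdot10^7$ & $<6.6\cdot10^{12}$\\
\bottomrule
\end{tabular}
\end{center}
In each column $B_n>\omega^{-n}$ for $n<m$, so
Proposition~\ref{prop:chain} applies.

Every element of $\cE$ exceeds $4.7\cdot10^8$ \cite{kw}. The first column
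therefore shows that $\cE$ has no four elements with successive ratios at
least $10$, which proves (i). The second shows that it has no three
elements $k\ge10^{13}$ with successive ratios at least $300$, which proves
(iii).

Since $1.26^{10}>10$, Lemma~\ref{lem:waring}(c) shows that $x_k$ takes at
most ten values on $\cE\cap[K,10K)$. By (i) it takes at most thirty values
on $\cE$. Each value is taken on a block, by Lemma~\ref{lem:waring}(b).
This proves (ii).
\end{proof}

\begin{remark}
The conditions $2u^m<1$ and $G>0$ imply \eqref{eq:threshold}, which is
false for the Waring system when $m\le2$. No other choice of the
parameters $u$, $\omega$ and $b_j$ would reduce the number of intervals in
(iii).
\end{remark}

\subsection{A dimension linear in the inverse excess}

For Theorem~\ref{thm:ridout} the number of variables is large. We truncate
the simplex by a small cube, so that the ratio $\omega$ can stay fixed.

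\begin{lemma}[Volume near the boundary]\label{lem:volume}
If $m\ge28$ and $c=4/m$, then $V(u)\le e^{-m(1-u)/10}V(1)$ for $0<u<1$.
\end{lemma}

\begin{proof}
The sum of $m$ independent uniform variables on $[0,c]$ is symmetric about
$2$, so $V(2)=c^m/2$. Hoeffding's inequality \cite{hoeffding} gives
$V(1)\le c^m\exp(-2/(mc^2))=c^me^{-m/8}$. The function $\log V$ is concave
by the Brunn--Minkowski inequality. Hence
\[
 \frac{\log V(1)-\log V(u)}{1-u}\ge\log V(2)-\log V(1)
 \ge\frac m8-\log2\ge\frac m{10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ridout}]
Use the cube shape, with
\[
 m=\lceil80\,\delta^{-1}\log(3r)\rceil,\quad c=\frac4m,\quad
 u=1-\frac\delta8,\quad b_j=\frac j{2m},\quad\omega=10 .
\]
Lemma~\ref{lem:volume} gives $rV(u)\le V(1)/3$. Thus $\kappa\le1/2$ and
$E\le2r(h_0+1)$. Next, $B_n=n!\,(2m)^{-n}=8^{-n}\beta_n$, so
\eqref{eq:admissible} holds. Moreover
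\[
 \Gamma=\frac m4\,8^m,\qquad
 G=\frac\delta2-\frac{\rho\delta}8\ge\frac\delta4 .
\]

Suppose that $\xi_1,\ldots,\xi_m$ are solutions whose levels satisfy
$t_1\ge10^m(h_0+1)$ and $t_{i+1}\ge10t_i$. The choice of $m$ gives
$m\le e^{m/10}$, $r^2\le e^{m/40}$ and $8/\delta\le m$. Since
$e^{1/8}<5/4$,
\[
 t_1>mr^28^m(h_0+1)\ge\max\bigl(2r\Gamma E,\ E/G,\ 2r(h_0+1)\bigr).
\]
By Lemma~\ref{lem:gap}(b), we have $h(\xi_i)/t_i\ge1/(2r)$. All the
conditions \eqref{eq:chain} are then satisfied, contrary to
Proposition~\ref{prop:chain}.

For each solution counted in the theorem choose one level
$t\ge\max(h_0+1,2/\delta)$. By Lemma~\ref{lem:gap}(a), these levels are
distinct and have successive ratios at least $1+\delta/2$. Those below
$10^m(h_0+1)$ lie in $m$ intervals $[K,10K)$. By what we have just proved,
the others lie in $m-1$ such intervals. Each interval contains at most
\[
 1+\frac{\log10}{\log(1+\delta/2)}
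 \le1+\frac{\log10}{\delta\log(3/2)}\le\frac7\delta
\]
levels. As $m\le81\,\delta^{-1}\log(3r)$, the number of solutions is at
most $14m/\delta\le1200\,\delta^{-2}\log(3r)$.
\end{proof}

\subsection{Powers of an arbitrary rational number}

\begin{proof}[Proof of Corollary~\ref{cor:mahler}]
Let $k\ge2/\delta$ satisfy $\|(a/b)^k\|\le a^{-\delta k}$. Let $N_k$ be an
integer nearest to $(a/b)^k$, and put $y_k=N_k(b/a)^k$. Then
$y_k\notin\{0,1\}$, and
\[
 |y_k-1|\le(b/a)^ka^{-\delta k},\qquad
 |y_k|_p\le|b/a|_p^k\quad\text{for every prime }p .
\]
Thus $y_k$ is a solution of level $k\log a\ge2/\delta$ of a fixed Ridout
system with $\cA=\{0,1\}$ and $\rho=1+\delta$. In this system $S$ consists
of $\infty$ and the primes dividing $b$, and $T$ consists of the primes
dividing $a$. By Theorem~\ref{thm:ridout}, $y_k$ takes at most
$1200\,\delta^{-2}\log6$ values.

Suppose that $y_k=y_{k'}=y$ and $k<j<k'$. The denominator of $y(a/b)^j$
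divides both a power of $a$ and a power of $b$, so this number is an
integer. Its distance from $(a/b)^j$ is at most
$(b/a)^{k'-j}a^{-\delta k'}\le a^{-\delta j}$. Hence $j$ also satisfies
the inequality of the corollary, and each value of $y_k$ accounts for at
most one maximal block. The integers $k<2/\delta$ add at most $2/\delta$
blocks. Since $1200\log6+2<2200$, the corollary follows.
\end{proof}

\end{document}
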